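# Higher Green functions at arbitrary CM points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the value of a principal higher Green function at any CM point of an orthogonal Shimura variety is a linear combination of logarithms of algebraic numbers, with the expected coefficient field and Galois action. Over $\mathbb Q$ this proves a conjecture of Yingkun Li. The theorem holds over every totally real field, and gives the analogue of the Gross–Zagier algebraicity conjecture for Shimura curves over such fields.

## 1. Introduction

### 1.1. Statement

Let $F\subset\mathbb R$ be a totally real field of degree $e$. We call the inclusion its *first place*. Let $(V,Q)$ be a quadratic space over $F$ of signature $(n,2)$, $n\ge1$, at the first place and positive definite at the others. Put $k=1+n/2$ and fix an integer $r\geq1$.

Let $D$ be the space of oriented negative planes in $V_{\mathbb R}=V\otimes_F\mathbb R$, and let
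$$X=\mathrm{GSpin}(V)(F)\backslash D\times \mathrm{GSpin}(V)(\hat F)/K$$
for a compact open subgroup $K$. Write $S(V)$ for the Schwartz functions on the finite adelic space $\hat V$, and $S(V)_{\mathbb Q}$ for the rational-valued ones. Put $R(x,z)=-Q(x_z)\ge0$, where $x_z$ is the projection of $x$ to $z\in D$.

For totally positive $m\in F$ and $\varphi\in S(V)^K$, the *higher Green function* is
$$\Phi_{m,\varphi}(z,h)=\sum_{x\in V,\ Q(x)=m}\varphi(h^{-1}x)\,\phi_r(m,R(x,z)),$$
$$\phi_r(m,R)=\frac{r!\,\Gamma(r+k-1)}{\Gamma(2r+k)}\,m^r s^{r+k-1}\,{}_2F_1(r+k-1,r+1;2r+k;s),\qquad s=\frac m{m+R}.$$
The series converges normally away from its *singular set*, the locus where $R(x,z)=0$ for some $x$ occurring in the sum [Br, BEY].

A *principal* higher Green function $\Phi$ on $X$ is defined as follows.

* If $F=\mathbb Q$, let $L\subset V$ be an even lattice. Let $f=\sum f_mq^m$ be weakly holomorphic of weight $2-k-2r$ for the dual Weil representation $\bar\rho_L$, with $K$-invariant coefficients $f_m\in\mathbb Q[L'/L]\subset S(V)_{\mathbb Q}$. Put $\Phi=\sum_{m>0}\Phi_{m,f_{-m}}$. This is the function studied in [BEY, Li, BLY].
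* If $F\ne\mathbb Q$, then $\Phi=\sum_i c_i\Phi_{m_i,\varphi_i}$ is a finite sum with $c_i\in F$ and $\varphi_i\in S(V)_{\mathbb Q}^K$. We require $\sum_ic_i\,g_{m_i}(\varphi_i)=0$ for every Hilbert cusp form $g=\sum g_mq^m$ of weight $\kappa=(k+2r,k,\dots,k)$ for the Weil representation of $V$ (see §2).

The second condition is the analogue of the first: by Serre duality, principal parts of weakly holomorphic forms are the relations among coefficients of cusp forms.

A CM point is given by a totally real field $F\subset M\subset\mathbb R$ and an orthogonal decomposition $V=W\oplus U$. Here $(W,Q_W)$ is a binary quadratic space over $M$, we have $Q|_W=\operatorname{tr}_{M/F}Q_W$, and $z_0=W\otimes_M\mathbb R$ is negative definite and given an orientation. The space $U$ is totally positive definite, possibly zero. Every special point arises this way, by decomposing $V$ under a maximal torus fixing it.

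We have $\mathrm{GSpin}(W)=E^\times$ for a CM extension $E/M$. Fix $h\in\mathrm{GSpin}(V)(\hat F)$ and put $x_t=[z_0,th]\in X$ for $t\in\hat E^\times$ (cf. [BKY]). We normalize the Artin symbol $\sigma_t\in\mathrm{Gal}(E^{\rm ab}/E)$ as in Shimura's reciprocity law, so that $x_t=\sigma_t(x_1)$. Let $E(x_1)\subset E^{\rm ab}$ be the field of definition of $x_1$ over $E$.

**Theorem 1.** *Let $\Phi$ be a principal higher Green function, and let $x_1$ be a CM point outside the singular sets of its terms. Let $(\lambda_j)$ be a $\mathbb Q$-basis of $M$. There are $N\ge1$ and $\alpha_j\in E(x_1)^\times$ such that*
$$\Phi(x_t)=\frac1N\sum_j\lambda_j\log|\sigma_t(\alpha_j)|\qquad\text{for all }t\in\hat E^\times .$$
*If $n=2$ and $M=F(\sqrt d)$ is quadratic over $F$, one may take for $(\lambda_j)$ a $\mathbb Q$-basis of $d^{r/2}F$.*

For $F=\mathbb Q$ this proves Li's conjecture [Li, Conjecture 1.6].

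Now let $B$ be a quaternion algebra over $F$, split at the first place and ramified at the other real places. For an order $\mathcal O\subset B$ put
$$G^m_{r+1}(z_1,z_2)=-2\sum_{\gamma\in\mathcal O,\ \operatorname{nrd}\gamma=m}\mathsf Q_r\Big(1+\frac{|z_1-\gamma z_2|^2}{2\operatorname{Im}z_1\operatorname{Im}\gamma z_2}\Big),$$
where $\mathsf Q_r$ is the Legendre function of the second kind. Let $\Gamma_{\mathcal O}\subset\mathrm{SL}_2(F)$ be the stabilizer of $1_{\hat{\mathcal O}}$ in the Weil representation. For an Eichler order of reduced discriminant $\mathfrak n$, it contains
$$\Gamma_0(\mathfrak n)=\mathrm{SL}_2(F)\cap\begin{pmatrix}\mathcal O_F&\mathfrak d_F^{-1}\\ \mathfrak n\mathfrak d_F&\mathcal O_F\end{pmatrix}.$$

**Corollary 2.** *Let finitely many $c_m\in F$ satisfy $\sum c_mg_m=0$ for every cusp form $g$ of weight $(2r+2,2,\dots,2)$ on $\Gamma_{\mathcal O}$. Let $z_j$ have CM by $F(\sqrt{d_j})\subset B$, with $(z_1,z_2)$ outside the singular sets. Then*
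$$(d_1d_2)^{r/2}\sum_m c_m\,m^r\,G^m_{r+1}(z_1,z_2)$$
*is an $F$-linear combination of numbers $\log|\alpha|$ with $0\neq\alpha\in F(\sqrt{d_1},\sqrt{d_2})^{\rm ab}$.*

For example, the $(2,3,7)$ triangle group comes from a maximal order over $F=\mathbb Q(\cos 2\pi/7)$, with $\mathfrak n=1$ and narrow class number one. It has no cusp forms of weight $4,6,8,10$. By Jacquet–Langlands, the corollary applies to its Green functions $G_2,\dots,G_5$ themselves.

### 1.2. Previous results

Gross and Zagier [GZ, GKZ] conjectured algebraicity on $X_0(N)^2$. After work of Zhang, Mellit and Viazovska on that case, the following were proved, all for $F=\mathbb Q$.

* Bruinier, Ehlen and Yang [BEY, Theorem 5.5] proved the case $M=\mathbb Q$; see [Li, §1.2].
* Li [Li] proved algebraicity of the *differences* $\Phi(x_t)-\Phi(x_{t'})$ for every $M$. He conjectured it for single values, and proved some cases with $[M:\mathbb Q]=2$.
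* Bruinier, Li and Yang [BLY] proved the case where $E/\mathbb Q$ is biquadratic. This completed the original Gross–Zagier conjecture. They list the other quartic cases as open, and note that CM fields of degree greater than four need new ideas. For related recent work on non-Galois quartic fields see [T].

To my knowledge, algebraicity of single values was open for every $M$ with $[M:\mathbb Q]\ge3$, and for every base field $F\ne\mathbb Q$. We quote [BEY] for $M=\mathbb Q$ and prove all cases $M\ne\mathbb Q$, without using the theorems of [Li] or [BLY]. We do not determine $N$ or the prime factorization of the $\alpha_j$.

### 1.3. Method

Brown and Fonseca [BF] show that the classical higher Green function is one entry of a tensor-valued period. At a CM point, a Hodge tensor cuts out an extension of Tate objects, and algebraicity follows if this extension is Kummer. They deduce the Kummer property from a standard conjecture on motives, and prove it in level one and weight four.

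We use their mechanism, replacing the conjecture by a deformation. The period is linear in the Hodge tensor. If the tensor stays Hodge along a Shimura subvariety of positive dimension, the period comes from the logarithm of a rational function on that subvariety. Two further steps are needed.

1. The tensor attached to a CM point need not deform. After enlarging $V$ by a definite space, it becomes a sum of $r+1$ tensors that do (§5).
2. A rational function is determined by its divisor only up to a constant. We remove the constant using a compact group that acts only on the added space (§4). This is why we obtain single values rather than differences.

We carry this out with real periods and their generating series, so no motives appear in the proof. Several tools are borrowed. Enlarging $V$ goes back to Borcherds [Bo] and, in this context, Viazovska [Vi]. Rankin–Cohen brackets are used in [BEY, Li], and multiplication by cusp forms followed by a partition of unity in [Li]. Division by theta series appears in [YZZ]. Comparing two kinds of Green function through a modular form follows [ES].

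**Conventions for the proof.** Assume $M\neq\mathbb Q$. Absorb $h$ into the Schwartz functions, so that $h=1$. Let $\mathcal C$ be the space of real functions on $E^\times\backslash\hat E^\times$ that are invariant under an open subgroup. Let $\Lambda\subset\mathcal C$ be the $\mathbb Q$-span of the functions $t\mapsto\log|\sigma_t\alpha|$ with $0\ne\alpha\in E^{\rm ab}$.

Put $\mathfrak V=d^{r/2}F$ in the last case of Theorem 1, and $\mathfrak V=M$ otherwise. Let $\mathfrak V\Lambda\subset\mathcal C$ be the span of products. It suffices to prove
$$\big(t\mapsto\Phi(z_0,t)\big)\in\mathfrak V\Lambda. \tag{1}$$
Indeed, averaging over the stabilizer of $x_1$ then replaces each $\alpha$ by a norm to $E(x_1)$.

## 2. Modular forms and invariant tensors

Write $q^m=e^{2\pi i\operatorname{tr}(m\tau)}$ for $\tau\in\mathbb H^e$. Let $\psi$ be the character of $\hat F$ with $\psi(b)=e^{2\pi i\operatorname{tr}b}$ for $b\in F$. For any quadratic space $V$ over $F$, with Fourier transform $\mathcal F$, set
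$$\varphi\,|\begin{pmatrix}1&b\\0&1\end{pmatrix}=\psi(bQ)\varphi,\qquad \varphi\,|\begin{pmatrix}1&0\\c&1\end{pmatrix}=\mathcal F^{-1}\big(\psi(-cQ)\mathcal F\varphi\big).$$

A *form of type $V$* and weight $w$ is a linear map $g:S(V)\to C^\infty(\mathbb H^e)$ such that $g(\varphi)|_w\gamma=g(\varphi|\gamma)$ for these matrices, with $b,c\in F$. The slash operator uses the principal branch of $(c\tau+1)^{-w}$. We also allow $g$ to be defined on a stable subspace of $S(V)$.

This is the usual transformation law for the Weil representation, written on generators of $\mathrm{SL}_2(F)$. Our weights are congruent to $\dim V/2$ modulo $1$, and each $g(\varphi)$ transforms under a congruence subgroup. The type of a product is the orthogonal sum of the types. Restricting a form over $M$ to the diagonal $\mathbb H^e$ replaces the quadratic form by its trace to $F$. For totally positive definite $U$, the series $\theta_U(\varphi)=\sum_{u\in U}\varphi(u)q^{Q(u)}$ has type $U$.

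Let $W'$ be a quadratic space over $M$ of dimension $2l$, let $U'$ be totally positive definite over $F$, and put $V'=W'\oplus U'$ over $F$. Let $\Sigma$ be the set of $F$-embeddings $M\to\mathbb R$, so that $M\otimes_F\mathbb R=\mathbb R^\Sigma$. Call a polynomial $T$ on $V'_{\mathbb R}$ *$W'$-invariant* if
$$T(w,u)=\mathsf T(Q_{W'}(w),u)$$
for a polynomial $\mathsf T$ on $\mathbb R^\Sigma\times U'_{\mathbb R}$. In the applications, such a tensor has Hodge type $(0,0)$ along the whole Shimura subvariety of $W'$.

The map $(w,u)\mapsto(Q_{W'}(w),u)$ is dominant and defined over $F$. So if $T$ has coefficients in $\mathfrak V$ in an $F$-basis, then $\mathsf T(\nu,u)\in\mathfrak V$ for all $\nu\in M$ and $u\in U'$.

Let $A$ be a linear map from $S(W')$, or a subspace of it, to $C^\infty(\mathbb H^{[M:\mathbb Q]})$. Define
$$[A]_T(\varphi_1\otimes\varphi_2)=\sum_{u\in U'}\varphi_2(u)\,q^{Q(u)}\,\big(\mathsf T(\partial,u)A(\varphi_1)\big)\big|_{\mathbb H^e},\qquad \partial=\Big(\frac1{2\pi i}\frac{\partial}{\partial\tau_\iota}\Big)_{\iota\in\Sigma}.$$

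**Lemma 3.** *Suppose that $T$ is $W'$-invariant, harmonic and homogeneous of degree $2r$, and that $A$ has type $W'$ and parallel weight $l$. Then $[A]_T$ has type $V'$ and weight $(k'+2r,k',\dots,k')$, where $k'=\dim_FV'/2$.*

*Proof.* Write $\mathsf T(\nu,u)=\sum_jp_j(\nu,Q(u))H_j(u)$ with linearly independent homogeneous harmonic polynomials $H_j$ on $U'_{\mathbb R}$. Put $k_\iota=l$ for $\iota\in\Sigma$, and $k_0=\dim U'/2+\deg H_j$. (Omit the index $0$ if $U'=0$.) Harmonicity of $T$ says
$$\sum_{i\in\Sigma\cup\{0\}}\big(x_i\partial_{x_i}^2+k_i\partial_{x_i}\big)p_j=0. \tag{2}$$
The theta series $\theta_{H_j}$ of $U'$ with polynomial $H_j$ has type $U'$ and first weight $k_0$. Moreover, $[A]_T$ is the sum of the diagonal restrictions of $p_j(\partial)(A\otimes\theta_{H_j})$.

It remains to check the Rankin–Cohen property: $p_j(\partial)$ followed by restriction intertwines the weights $(k_i)$ with the weight $\sum k_i+2\deg p_j$. This is an identity of differential operators with polynomial coefficients. It is clear for translations and dilations. For the third generator $\sum(\tau_i^2\partial_{\tau_i}+k_i\tau_i)$ of $\mathfrak{sl}_2$, both sides vanish at the origin by (2), and translation gives the identity everywhere. Only holomorphic derivatives occur, so the covariance also holds for smooth functions. ∎

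## 3. Green kernels

Let $V$ be as in §1.1, and put $y=4\pi\operatorname{Im}\tau_1$. In first weight $w$ we use the raising and lowering operators
$$\delta=\frac1{2\pi i}\partial_{\tau_1}-\frac wy,\qquad \mathsf L=-8\pi i(\operatorname{Im}\tau_1)^2\partial_{\bar\tau_1}.$$
On the coefficient $u(y)$ of $q^m$ they act as $m-\partial_y-w/y$ and $y^2\partial_y$. They satisfy $\mathsf L\delta-\delta\mathsf L=w$.

For $x\in V$ write $m=Q(x)$, $R=R(x,z)$ and $\vartheta=ye^{-yR}$. The Siegel theta function
$$\Theta(\varphi)(\tau,z,h)=\sum_x\varphi(h^{-1}x)\,\vartheta\,q^{Q(x)}$$
has type $V$ and weight $(k-2,k,\dots,k)$ [Br, §3].

Let $\Delta\le0$ be the Laplacian on $D$, normalized as one quarter of the sum of the squares of the $2n$ standard boosts. On functions of $R$ it is
$$\Delta u=R(m+R)u''+(m+kR)u'.$$

In this section we allow $r=0$. Put
$$\mu_r=r(r+k-1),\qquad J_r(a,b)=\sum_j(-1)^j\binom rj\binom{r+k-2}ja^jb^{r-j}.$$
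Let $\beta(s)=\int_1^\infty e^{-su}\,du/u$. Then $\beta(s)+\log s+\gamma_0$ is entire and vanishes at $0$, where $\gamma_0$ is Euler's constant. For a constant $\omega$ define
$$\eta_r=\begin{cases}J_r(-R-\partial_y,\,m+R)\,\beta(yR),&R>0,\\ -J_r(-\partial_y,\,m)(\log y+\omega),&R=0.\end{cases}$$

**Lemma 4.**

(a) $\mathsf L\eta_r=-\delta^r\vartheta$.

(b) $(\Delta-\mu_r)\eta_r=\delta^{r+1}\vartheta$ *if $R>0$, and also if $x=0$ and $r\ge1$.*

(c) *The function $\eta_r+J_r(-R,m+R)\log R$ of $R>0$ extends to an entire function. Its value at $0$ is $-J_r(-\partial_y,m)(\log y+\gamma_0)$.*

(d) *For $m>0$ we have $(\Delta-\mu_r)\phi_r=0$, and $\phi_r+J_r(-R,m+R)\log R$ is analytic at $R=0$.*

*Proof.* (a) In both cases $\partial_y\eta_r=-e^{-yR}J_r(-\partial_y,m+R)\,y^{-1}$. Hence
$$-\mathsf L\eta_r=ye^{-yR}\sum_j\binom rj\binom{r+k-2}j\,j!\,(-y)^{-j}(m+R)^{r-j}.$$
This equals $\delta^r\vartheta$, by induction on $r$.

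(b) For $r=0$, both sides equal $(y(m+R)+1-k)e^{-yR}$. Applying $\mathsf L$ gives $\Delta\vartheta=-\mathsf L\delta\vartheta$, which holds for all $x$ by continuity. Since $\sum_{j=1}^r(k-2+2j)=\mu_r$, the commutation relation gives
$$\mathsf L\delta^{r+1}\vartheta=(\mu_r-\Delta)\delta^r\vartheta.$$
By (a), the difference of the two sides of (b) is therefore independent of $y$. In the stated cases it tends to $0$ as $y\to\infty$.

(c) This follows from the expansion of $\beta$.

(d) The equation $(\Delta-\mu_r)u=0$ is hypergeometric in the variable $1+R/m$, with parameters $(r+k-1,-r;k-1)$. The function $\phi_r$ is its decaying solution at infinity. Both exponents at $R=0$ vanish, and the normalization gives $\phi_r\sim-m^r\log R$. Thus $\phi_r+u\log R$ is analytic, where $u$ is the unique analytic solution with $u(0)=m^r$. Taking the coefficient of $\log R$ in (b) shows that $u=J_r(-R,m+R)$. ∎

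## 4. The Kummer step

In this section modular forms are over $M$. Let $P=M^4$ with the sum of four squares, and fix a compact open subgroup $C\subset\mathrm{Spin}(P)(\hat M)$. Let $S^0(P)\subset S(P)$ consist of the functions with $C$-average zero. This space is stable under the Weil representation and is spanned by rational-valued functions. Its elements vanish at $0$.

**Lemma 5.** *The series $\theta_P(\chi)$, $\chi\in S^0(P)$, have no common zero.*

*Proof.* Take $0\neq p_0\in P$ and put $\nu=Q_P(p_0)$. Since $P$ is definite, a compact subset of $\hat P$ contains only finitely many rational vectors of norm $\nu$. The orbit $Cp_0$ is compact and infinite, so $cp_0\notin P$ for some $c\in C$.

Let $\chi'$ be the characteristic function of a sufficiently small compact open neighbourhood of $p_0$. Then $\chi'-c\chi'$ lies in $S^0(P)$, and its theta series has $\nu$-th coefficient $1$. So the common zero set is a proper closed set. It is stable under $\mathrm{SL}_2(M)$, which is dense in $\mathrm{SL}_2(M\otimes_{\mathbb Q}\mathbb R)$. Hence it is empty. ∎

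For $\omega\in\mathcal C$ and $\varphi\in S(W)$ put
$$\xi_\omega(\varphi)=\varphi(0)\big(\log y+\omega(t)\big)-\sum_{0\ne w\in W}\varphi(t^{-1}w)\,\beta\big(y|Q_W(w)|\big)\,q^{Q_W(w)}.$$
The forms below depend on $t\in\hat E^\times$. For each Schwartz function, this dependence factors through a finite quotient of $E^\times\backslash\hat E^\times$.

**Proposition 6.** *There are $\omega\in\mathcal C$ and a form $A$ of type $W\oplus P$ and parallel weight $3$, defined on $S^0=S(W)\otimes S^0(P)$, such that*
$$A(\varphi\otimes\chi)=A^+(\varphi\otimes\chi)+\xi_\omega(\varphi)\,\theta_P(\chi).$$
*Here $A^+$ is a convergent $q$-series with totally positive exponents. Its coefficients lie in $\Lambda$ when $\varphi$ and $\chi$ are rational-valued.*

*Proof.* The space $W'=W\oplus P$ has signature $(4,2)$ at the first place of $M$. Let $Y$ be its $\mathrm{GSpin}$ Shimura variety, at a sufficiently small level normalized by $C$. Such levels are cofinal. Since $M\ne\mathbb Q$, the variety $Y$ is smooth and projective over $M$. We use three standard facts.

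* **(Y1)** The group $C$ acts on $Y$ over $M$, through a finite quotient $\bar C$. It preserves every component of $Y(\mathbb C)$, by strong approximation for $\mathrm{Spin}(W')$.
* **(Y2)** We have $H^1(Y(\mathbb C),\mathbb Q)=0$, because lattices in $\mathrm{SO}(4,2)$ have property (T). So a divisor over $M$ with zero rational cohomology class has a multiple which is the divisor of a rational function over $M$.
* **(Y3)** For $\varphi\in S^0_{\mathbb Q}$ and totally positive $\nu$, the special divisor $Z(\nu,\varphi)$ is defined over $M$. On the uniformization it is $\sum_{Q(x)=\nu}\varphi(h^{-1}x)\{z\perp x\}$. The map $\varphi\mapsto\sum_\nu[Z(\nu,\varphi)]q^\nu$ is a holomorphic form of type $W'$ and parallel weight $3$, with coefficients in $\mathcal H=\varinjlim H^2(Y(\mathbb C),\mathbb Q)$. It is the class of the Kudla–Millson theta form [KM, Ku]. There is no constant term, because $\varphi(0)=0$.

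*Step 1: a modular form with values in functions on $Y$.* By (Y1), a locally constant function with $C$-average zero vanishes. So $\Delta$ has a continuous inverse on the smooth functions with $C$-average zero.

For $\varphi\in S^0$, the theta function $\Theta(\varphi)$ of $W'$ has $C$-average zero. Put
$$\tilde A(\varphi)=-\Delta^{-1}\delta\Theta(\varphi).$$
This is independent of the level, and has type $W'$ and parallel weight $3$. Let $\tilde A_\nu$ be its coefficient of $q^\nu$, a function of $(y,z,h)$. Set
$$a_\nu(\varphi)=\tilde A_\nu(\varphi)+\sum_{x\neq0,\ Q(x)=\nu}\varphi(h^{-1}x)\,\beta(yR(x,z)).$$

By Lemma 4(b) with $r=0$, the function $a_\nu$ is harmonic off its singular set. It has $C$-average zero. Locally it is a smooth function minus $\sum\varphi(h^{-1}x)\log R(x,z)$, summed over the finitely many $x$ whose divisors pass through the point.

These three properties determine $a_\nu$. Indeed, the difference of two such functions is smooth and harmonic, hence locally constant, hence zero. In particular $a_\nu$ is independent of $y$, and it vanishes unless $\nu$ is totally positive.

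*Step 2: restriction to the CM points.* The vectors of $W'$ orthogonal to $z_0$ are those of $P$, and $t$ fixes them. Put
$$n_\nu(\varphi)=\sum_{Q_P(p)=\nu}\varphi(0,p),$$
$$a_\nu^*(\varphi)(t)=\lim_{z\to z_0}\Big(a_\nu(\varphi)(z,t)+\sum_{Q_P(p)=\nu}\varphi(0,p)\log R(p,z)\Big).$$
The expansion of $\beta$ at $0$ gives
$$\tilde A|_{(z_0,t)}=\sum_{\nu\gg0}a_\nu^*\,q^\nu+\xi_{\gamma_0}\,\theta_P. \tag{3}$$

*Step 3: algebraicity.* Consider finitely many totally positive $\nu_i$ and $\varphi_i\in S^0_{\mathbb Q}$. We claim that
$$\sum_i[Z(\nu_i,\varphi_i)]=0\ \text{ and }\ \sum_in_{\nu_i}(\varphi_i)=0\quad\Longrightarrow\quad\sum_ia^*_{\nu_i}(\varphi_i)\in\Lambda. \tag{4}$$

We may multiply all the $\varphi_i$ by a common positive integer. By (Y2), we may thus assume that $Z=\sum Z(\nu_i,\varphi_i)$ is the divisor of a rational function $\Psi_0$ over $M$. Since $Z$ has $C$-average zero, the function
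$$\Psi=\prod_{c\in\bar C}\Psi_0/c^*\Psi_0$$
has divisor $|\bar C|Z$. It is defined over $M$, and $\log|\Psi|$ has $C$-average zero. Rescale the $\varphi_i$ so that $\operatorname{div}\Psi=Z$.

The function $R(x,z)$ is a smooth positive multiple of the squared absolute value of a local equation for $\{z\perp x\}$. So the uniqueness argument of Step 1 gives the exact equality
$$\sum_ia_{\nu_i}(\varphi_i)=-\log|\Psi|^2 .$$

The CM points may lie on $Z$, so we evaluate along a curve. Put $n(p)=\sum_{i:\,\nu_i=Q_P(p)}\varphi_i(0,p)$, so that $\sum_pn(p)=0$. Choose $0\neq\ell\in P$ not orthogonal to any of the finitely many $p$ that contribute to these sums. The Shimura curve $Y_\ell$ of $W\oplus M\ell$ maps to $Y$ over $M$ and contains the points $[z_0,t]$. On its symmetric domain,
$$R(p,z)=\frac{(p,\ell)^2}{(\ell,\ell)^2}\,R(\ell,z).$$
Thus a punctured neighbourhood of $[z_0,t]$ in $Y_\ell$ avoids $Z$, and
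$$\sum_ia^*_{\nu_i}(\varphi_i)(t)=-\lim_{z\to z_0}\log\big|\Psi|_{Y_\ell}(z,t)\big|^2+\sum_pn(p)\log\,(p,\ell)^2 .$$

The limit is finite, so the rational function $\Psi|_{Y_\ell}$ is regular and nonzero at $[z_0,t]$. It is defined over $M$. By Shimura reciprocity its value there is $\sigma_t(\alpha)$, for one nonzero $\alpha\in E^{\rm ab}$. Since also $(p,\ell)\in M^\times$, this proves (4).

*Step 4: correction by a holomorphic form.* Regard $a^*$ and $([Z],n)$ as $\mathbb Q$-linear maps on $\bigoplus_{\nu\gg0}S^0_{\mathbb Q}$. By (4), the map $a^*$ modulo $\Lambda$ factors through $([Z],n)$. So there are a $\mathbb Q$-linear map $\rho:\mathcal H\to\mathcal C$ and $\omega_0\in\mathcal C$ such that
$$a_\nu^*(\varphi)-\rho[Z(\nu,\varphi)]-\omega_0\,n_\nu(\varphi)\in\Lambda\qquad(\nu\gg0,\ \varphi\in S^0_{\mathbb Q}).$$
Put
$$A(\varphi)=\tilde A(\varphi)|_{(z_0,t)}-\sum_\nu\rho[Z(\nu,\varphi)](t)\,q^\nu,\qquad\omega=\gamma_0+\omega_0 .$$
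By (Y3), $A$ has the required type and weight. For each $\varphi$ the classes $[Z(\nu,\varphi)]$ span a finite-dimensional space, so the dependence on $t$ is as stated. Equation (3) gives the required expansion. The series $A^+$ converges because it is the Fourier series of the smooth function $A-\xi_\omega\theta_P$. ∎

From now on $\omega$ is this function, and we use $\omega(t)$ in the definition of $\eta_r$.

## 5. Decomposing the Hodge tensor

The Hodge tensor attached to $z_0$ is
$$T(x)=J_r\big(Q(x_{z_0}),\,Q(x_{z_0^\perp})\big).$$
It is harmonic, since $J_r$ satisfies (2) with weights $(1,k-1)$. It is $W$-invariant, and $\mathsf T(\nu,u)$ has degree at most $r$ in $\nu$.

Its coefficients lie in $M$, because $Q(x_{z_0})=Q_W(w)$ for $x=(w,u)\in V$. If $n=2$ and $[M:F]=2$, the two arguments of $J_r$ are conjugate over $F$, and $J_r(b,a)=(-1)^rJ_r(a,b)$. So in all cases $T$ has coefficients in $\mathfrak V$.

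By the definitions and Lemma 4(a),
$$\mathcal N(\varphi):=[\xi_\omega]_T(\varphi)=-\sum_{x\in V}\varphi(t^{-1}x)\,\eta_r\,q^{Q(x)},\qquad \mathsf L\mathcal N=\delta^r\Theta|_{(z_0,t)}, \tag{5}$$
where $\eta_r$ is evaluated at $z_0$.

Let $P_1,\dots,P_{r+1}$ be copies of $P$. Let $P_0=(F,x^2)$ if $F\ne\mathbb Q$ and $n$ is odd, and $P_0=0$ otherwise. Over $F$, put
$$P^*=P_0\oplus P_1\oplus\dots\oplus P_{r+1},\qquad V'=V\oplus P^*,\qquad \mathcal S=S(P_0)\otimes S^0(P)^{\otimes(r+1)}.$$
Write $\theta=\theta_{P^*}$. The series $\theta(\chi)$, $\chi\in\mathcal S$, have no common zero on $\mathbb H^e$. This follows from Lemma 5 and the same density argument for $P_0$.

**Lemma 7.** *Regard $T$ as a polynomial on $V'_{\mathbb R}$. Then $T=T_1+\dots+T_{r+1}$, where $T_i$ is harmonic, homogeneous of degree $2r$, $(W\oplus P_i)$-invariant, and has coefficients in $\mathfrak V$.*

*Proof.* An $(r+1)$-fold finite difference kills polynomials of degree at most $r$. Hence
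$$T(w,u)=\sum_{\emptyset\ne I\subset\{1,\dots,r+1\}}(-1)^{|I|+1}\;\mathsf T\Big(Q_W(w)+\sum_{i\in I}Q_P(p_i),\ u\Big).$$
The term indexed by $I$ is $(W\oplus P_i)$-invariant for each $i\in I$. Group the terms according to $i=\min I$, and apply the projection onto harmonic polynomials on $V'_{\mathbb R}$.

This projection is a rational linear combination of the operators $Q^j\square^j$, where $\square$ is the Laplace operator of $V'$. It therefore preserves invariance and the coefficient space $\mathfrak V$. It fixes $T$. ∎

**Proposition 8.** *There is a form $\mathcal A$ of type $V'$ and weight $\kappa'=(k'+2r,k',\dots,k')$, $k'=\dim_F V'/2$, defined on $S(V)\otimes\mathcal S$, such that*
$$\mathcal A(\varphi\otimes\chi)=\mathcal A^+(\varphi\otimes\chi)+\mathcal N(\varphi)\,\theta(\chi).$$
*Here $\mathcal A^+$ is a convergent $q$-series with totally positive exponents. Its coefficients lie in $\mathfrak V\Lambda$ when $\varphi$ and $\chi$ are rational-valued.*

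*Proof.* Put $\mathcal A=\sum_i[A]_{T_i}$ and $\mathcal A^+=\sum_i[A^+]_{T_i}$, where the $i$-th bracket is formed with $W'=W\oplus P_i$. Lemma 3 gives the type and weight. Each coefficient of $\mathcal A^+$ is a finite rational combination of products $\mathsf T_i(\nu,u)A^+_\nu$, so it lies in $\mathfrak V\Lambda$.

For the remaining part, note that
$$\partial\big(q^{Q_P(p)}\xi_\omega\big)=q^{Q_P(p)}\big(\partial+Q_P(p)\big)\xi_\omega.$$
Hence $[\xi_\omega\theta_P]_{T_i}$ equals $[\xi_\omega]_{T_i}$, where the latter bracket is formed for $V'=W\oplus(U\oplus P^*)$. By linearity in the tensor, these sum to $[\xi_\omega]_T$. Since $T$ does not involve $P^*$, this is $\mathcal N\theta$. ∎

## 6. Proof of Theorem 1 for $F=\mathbb Q$

**A partition of unity.** Let $L_1\subset P^*$ be an even lattice whose completion is stable under $C^{r+1}$, and put $\mathcal S_1=\mathcal S\cap\mathbb C[L_1'/L_1]$. These spaces are defined over $\mathbb Q$, are stable under $\mathrm{SL}_2(\mathbb Z)$, and exhaust $\mathcal S$ as $L_1$ shrinks.

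Once $\theta(\mathcal S_1)\neq0$, its common zeros form finitely many $\mathrm{SL}_2(\mathbb Z)$-orbits. Shrinking $L_1$, we may assume there are none. Then $\theta$ is a surjection from the bundle of $\mathcal S_1$-valued forms of weight $-\dim P^*/2$ onto the trivial bundle. On an affine modular curve of sufficiently divisible level, it is surjective on global sections.

Averaging to level one gives a weakly holomorphic $\mathcal S_1$-valued form $f'$ for $\bar\rho_{L_1}$ with
$$\theta(f')=1 .$$
Spaces of weakly holomorphic forms for Weil representations have bases with rational coefficients [Mc]. Applying a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to the coefficients, we may assume that $f'$ has rational coefficients.

**Stokes' theorem.** By Proposition 8,
$$\mathcal G=\mathcal A(f\otimes f')=\mathcal A^+(f\otimes f')+\mathcal N(f)$$
is a smooth scalar form of weight $2$ for $\mathrm{SL}_2(\mathbb Z)$. By (5), $\mathsf L\mathcal G=(\delta^r\Theta)(f)$.

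The function $\Phi$ is the regularized theta lift of $(-\delta)^rf$ [BEY, §4]. Write $\tau=u+iv$, and let $\mathcal D_{v_0}$ be the standard fundamental domain truncated at height $v_0$. Moving $\delta^r$ onto the theta function produces boundary terms that are $O(1/v_0)$. Thus
$$\Phi(z_0,t)=\lim_{v_0\to\infty}\frac1{4\pi}\int_{\mathcal D_{v_0}}(\delta^r\Theta)(f)\,\frac{du\,dv}{v^2}=\lim_{v_0\to\infty}\int_0^1\mathcal G(u+iv_0)\,du .$$

The constant Fourier coefficient of $\mathcal N(f)$ is $-\sum_xf_{-Q(x)}(t^{-1}x)\,\eta_r$. We show that it tends to $0$.

First consider the terms with $R>0$. In this sum $Q(x)$ is bounded above, and $Q+2R$ is positive definite. So the number of terms with $R\le R_0$ grows polynomially in $R_0$. The coefficients $f_{-Q(x)}$ are $O(e^{c\sqrt R})$ for some $c$. For $y\ge1$, the kernel $\eta_r$ is bounded by $e^{-yR}$ times a polynomial in $R$. Hence the sum of these terms tends to $0$.

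The terms with $R=0$ contribute
$$(\log y+\omega)\sum_{x\in U}f_{-Q(x)}(x)\,Q(x)^r+O(1/y).$$
The displayed sum is the total multiplicity of the singularity of $\Phi$ at $x_1$, which is zero.

Therefore $\Phi(z_0,t)$ is the constant coefficient of $\mathcal A^+(f\otimes f')$. This is a finite sum of coefficients of $\mathcal A^+$ at rational-valued Schwartz functions. So (1) holds. ∎

## 7. Proof of Theorem 1 for $F\ne\mathbb Q$

Now $\dim V'$ is even, so $\kappa'$ is integral.

**Lemma 9.** *Let $G$ be a holomorphic form of type $V'$ and weight $\kappa'$ on $S(V)\otimes\mathcal S$. Let $\pi:\mathbb C\to F$ be $F$-linear. Applying $\pi$ to the coefficients of $G(\varphi)$, for rational-valued $\varphi$, defines a holomorphic form $\pi G$ of the same type and weight.*

*Proof.* The actions of $\mathrm{SL}_2(F)$ on $S(V')$ and on Hilbert modular forms of congruence level extend by continuity to $\mathrm{SL}_2(\hat F)$. Let $\sigma\in\mathrm{Aut}(\mathbb C)$ act on roots of unity by $s\in\hat{\mathbb Z}^\times$. Put $\gamma_s=\operatorname{diag}(s,1)\,\gamma\operatorname{diag}(s,1)^{-1}$.

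We use Shimura's theorem [Sh, §1]. If $g$ is a Hilbert modular form of integral weight, conjugating its coefficients gives a form $g^\sigma$ whose weight is permuted by $\sigma$, and
$$(g|\gamma)^\sigma=g^\sigma|\gamma_s .$$
The formulas of §2 give the same rule $\sigma(\varphi|\gamma)=(\sigma\varphi)|\gamma_s$ for Schwartz functions. If $\sigma$ fixes $F$, it preserves $\kappa'$. Then $\varphi\mapsto G(\sigma^{-1}\varphi)^\sigma$ is again a form of type $V'$ and weight $\kappa'$.

Fix $\gamma$ and a rational-valued $\varphi_0$. Write $\varphi_0|\gamma=\sum_{j\ge1} b_j\varphi_j$ with finitely many rational-valued $\varphi_j$. Consider the complex span of the tuples $(G(\varphi_j)^\sigma)_{j\ge0}$ for $\sigma\in\mathrm{Aut}(\mathbb C/F)$. Every tuple $(g_j)$ in it satisfies $g_0|\gamma=\sum b_jg_j$.

This span is finite-dimensional, since the forms have a common level. It is stable under $\mathrm{Aut}(\mathbb C/F)$, so its reduced echelon basis has coefficients in $F$. Hence it contains $(\pi G(\varphi_j))_j$, which proves the lemma. ∎

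**The generating series of Green functions.** The variety $X$ is compact and $\mu_r>0$. So $\Delta-\mu_r$ is invertible on smooth functions, at every level. Put
$$\mathcal B=-(\Delta-\mu_r)^{-1}\delta^{r+1}\Theta .$$
This is a form of type $V$ and weight $\kappa$. For $m$ not totally positive, set $\Phi_{m,\varphi}=0$. By Lemma 4(b)–(d), for every $m$ the function
$$\mathcal B_m(\varphi)+\sum_{Q(x)=m}\varphi(h^{-1}x)\,\eta_r-\Phi_{m,\varphi}$$
extends smoothly across the singular set and is killed by $\Delta-\mu_r$. Hence it is zero.

Letting $z\to z_0$ and using Lemma 4(c), we obtain
$$\mathcal B|_{(z_0,t)}=\mathcal B^++\mathcal N,\qquad \mathcal B^+(\varphi)=\sum_{m\gg0}b_m(\varphi)\,q^m,$$
where
$$b_m(\varphi)=\lim_{z\to z_0}\Big(\Phi_{m,\varphi}(z,t)+\sum_{x\in U,\ Q(x)=m}\varphi(x)\big(J_r(-R,m+R)\log R+(\gamma_0-\omega)m^r\big)\Big).$$
For rational-valued $\varphi$ this lies in $\mathcal C$. For the pairs $(m_i,\varphi_i)$ defining $\Phi$, the inner sum has no nonzero terms. Therefore
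$$\Phi(z_0,t)=\sum_ic_i\,b_{m_i}(\varphi_i)(t). \tag{6}$$

**Modularity modulo logarithms.** By Proposition 8, for each $t$ the difference
$$G=\mathcal B|_{(z_0,t)}\,\theta-\mathcal A=\mathcal B^+\theta-\mathcal A^+$$
is a holomorphic form of type $V'$ and weight $\kappa'$.

Let $\pi:\mathcal C\to F$ be any $F$-linear map that kills $\mathfrak V\Lambda$. Any finite set of the functions $G(\varphi\otimes\chi)$ depends on $t$ through a finite quotient. On functions on that quotient, $\pi$ is a finite sum of evaluations followed by $F$-linear maps $\mathbb R\to F$. So Lemma 9 shows that $\pi G$ is a holomorphic form of type $V'$ and weight $\kappa'$.

Since $\pi$ kills the coefficients of $\mathcal A^+$, we have an identity of formal $q$-series
$$\pi G(\varphi\otimes\chi)=\pi\mathcal B^+(\varphi)\cdot\theta(\chi). \tag{7}$$
It gives $\pi G(\varphi\otimes\chi)\,\theta(\chi')=\pi G(\varphi\otimes\chi')\,\theta(\chi)$. So the meromorphic function
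$$g(\varphi)=\pi G(\varphi\otimes\chi)/\theta(\chi)$$
is independent of the choice of $\chi$ with $\theta(\chi)\neq0$. It is holomorphic, because the $\theta(\chi)$ have no common zero. It has type $V$ and weight $\kappa$.

By Koecher's principle $g$ is holomorphic at the cusps. It is cuspidal because $\kappa$ is not parallel. Formal $q$-series whose exponents are zero or totally positive elements of a fractional ideal form an integral domain. So (7) gives $g=\pi\mathcal B^+$.

By (6) and the definition of a principal Green function,
$$\pi\big(\Phi(z_0,\cdot)\big)=\sum_ic_i\,g_{m_i}(\varphi_i)=0.$$
This holds for every $\pi$ that kills the $F$-subspace $\mathfrak V\Lambda$. So (1) holds, and Theorem 1 is proved. ∎

## 8. Proof of Corollary 2

Take $V=(B,\operatorname{nrd})$. Then $k=2$, and a component of $D$ is $\mathbb H^2$. The hypergeometric formula for $\mathsf Q_r$ gives $\phi_r(m,R)=2m^r\mathsf Q_r(1+2R/m)$. For $\operatorname{nrd}\gamma=m$, the quantity $1+2R(\gamma,z)/m$ is the hyperbolic cosine of the distance from $z_1$ to $\gamma z_2$. Hence
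$$\Phi_{m,1_{\hat{\mathcal O}}}\big((z_1,z_2),1\big)=-m^rG^m_{r+1}(z_1,z_2).$$

The $1_{\hat{\mathcal O}}$-component of a cusp form of type $V$ is a cusp form on $\Gamma_{\mathcal O}$. So $\sum c_m\Phi_{m,1_{\hat{\mathcal O}}}$ is principal when $F\neq\mathbb Q$.

When $F=\mathbb Q$, take $L=\mathcal O$. The group $\Gamma_{\mathcal O}$ fixes $1_{\hat{\mathcal O}}$, and the hypothesis says that the $c_m$ annihilate its cusp forms. By Serre duality there is a scalar weakly holomorphic form of weight $-2r$ on $\Gamma_{\mathcal O}$ with principal part $\sum c_mq^{-m}$ at $\infty$ and no other poles. Multiply it by $1_{\hat{\mathcal O}}$ and take the trace to $\mathrm{SL}_2(\mathbb Z)$. Here $\Gamma_{\mathcal O}\subset\mathrm{SL}_2(\mathbb Z)$: an element fixing $1_{\hat{\mathcal O}}$ preserves the lattice $\hat L\times\hat L'$ of translations and modulations fixing it, and $L$ contains the vector $1$ of norm one, so the matrix has integral entries. The trace is thus a form $f$ for $\bar\rho_L$ with principal part $\sum c_mq^{-m}1_{\hat{\mathcal O}}$. Its weight is negative, so it is determined by its principal part, and it has rational coefficients by [Mc]. So the sum is principal in this case too.

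Finally, let $\beta_j\in B$ have trace zero and square $d_j$, and fix $z_j$. The map $x\mapsto\beta_1x\beta_2$ is self-adjoint with square $d_1d_2$. Its real eigenspaces are the plane attached to $(z_1,z_2)$ and its orthogonal complement. So $(z_1,z_2)$ is a CM point with $M=F(\sqrt{d_1d_2})$ and $E=F(\sqrt{d_1},\sqrt{d_2})$. Whether or not $M=F$, Theorem 1 gives coefficients in $(d_1d_2)^{r/2}F$. ∎
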